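\documentclass{amsart}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbf R}
\newcommand{\V}{\mathcal V}
\newcommand{\negl}{\mathrm{negl}}

\begin{document}

\title[Navier--Stokes blow-up from small data]{Blow-up from arbitrarily small data\\ for the Navier--Stokes equations on a bounded domain\\ and the optimality of the energy estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a bounded domain in $\R^3$, smooth except at one boundary point, in which solutions of the unforced Navier--Stokes equations with the no-slip condition blow up in arbitrarily short time. The initial data are smooth, compactly supported, and arbitrarily small in $L^\infty$ and in $H^s$ for every $s<1$. The energy dissipated between time $t$ and the blow-up time $T$ tends to zero more slowly than any power of $T-t$. Thus, on arbitrary domains, the exponents in the $H^1$ existence theory and in the energy estimate cannot be improved.
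\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the problem
\begin{equation}\label{NS}
u_t+u\cdot\nabla u=\Delta u-\nabla p,\qquad \nabla\cdot u=0,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0
\end{equation}
on a domain $\Omega\subset\R^3$. Two facts need no assumption on the boundary. First, there is a global weak solution with
\begin{equation}\label{EI}
\|u(t)\|^2+2\int_0^t\|\nabla u\|^2\le\|u_0\|^2,
\end{equation}
where $\|\cdot\|$ is the $L^2$ norm. Second, this solution is strong for a time $c\|\nabla u_0\|^{-4}$, and for all time if $\|u_0\|\|\nabla u_0\|\le c$, with $c$ absolute; see \cite[Ch.~V]{So} and \cite{Mo}. We show that on a general domain the exponents in both statements are the best possible.

For smooth boundaries much more is true. Smallness of $u_0$ in $H^{1/2}$ or in $L^3$ gives a global strong solution \cite{FK,Ka,GM}. Xie \cite{X} proved the bound $\sup|u|^2\le(2\pi)^{-1}\|\nabla u\|\|\Delta u\|$ on every open set and used it to solve the vector Burgers equation there. The aim, proposed by Heywood, was a corresponding theory for \eqref{NS} on nonsmooth domains. On bounded Lipschitz domains this has been achieved: the Stokes version of Xie's bound holds \cite{BS}, and so do the $H^{1/2}$ and $L^3$ theories \cite{MM,To}.

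Singular solutions of the Navier--Stokes equations with a smooth external force were constructed recently \cite{OA,LR}; for rougher forces see \cite{GG}. Without a force, blow-up is known for Tao's averaged equation \cite{Ta}. We use no force and do not change the equation. Our solutions are axisymmetric without swirl, a class that is globally regular in $\R^3$ \cite{La,UY}. Axisymmetric flows also stay bounded in a certain cusp touching the axis, under a slip condition \cite{Zh}.

The domain is an infinite chain of hydraulic circuits. Each stores a pressure pulse as a current, and then shuts a valve, which sends a much shorter pulse to the next circuit. The plan of a chain of circuits with a delayed but abrupt transfer of energy, set off by a very small seed, is Tao's \cite{Ta}; see also \cite{Pa}. The use of tiny obstacles to produce a drag term is due to Cioranescu--Murat \cite{CM} and Allaire \cite{Al}. That a passive network can have gain greater than one was noticed by Epstein \cite{Ep}, and estimates of fractional time derivatives by the Fourier transform go back to Lions \cite{Li}. The main points here are a valve without moving parts, which shortens a pulse by an arbitrary factor at a fixed cost in energy, and an estimate that separates one circuit from its neighbours.

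Our domain is not Lipschitz, and its boundary has infinitely many components. We prove nothing about blow-up in smooth domains or in $\R^3$.

\section{The main results}

Let $C^\infty_{0,\sigma}(\Omega)$ be the space of solenoidal test fields and $\V$ its completion in the norm $\|\nabla\cdot\|$. A \emph{Leray--Hopf solution} is a weak solution of \eqref{NS} in $L^\infty_tL^2\cap L^2_t\V$ that is weakly continuous and satisfies \eqref{EI}. It is \emph{strong} on $[0,T)$ if it belongs to $C([0,T);\V)$. In that case it is the only Leray--Hopf solution on $[0,T)$, whatever the domain \cite[Theorem V.1.5.1]{So}.

\begin{theorem}\label{main}
There are a bounded domain $\Omega\subset\R^3$, whose boundary is $C^\infty$ except at one point, a sequence $u_0^N\in C^\infty_{0,\sigma}(\Omega)$, and positive times $T^N\to0$ with the following properties.

\textup{(a)} $u_0^N\to0$ uniformly, and in $H^s(\R^3)$ for every $s<1$.

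\textup{(b)} Problem \eqref{NS} with datum $u_0^N$ has a strong solution $u$ on $[0,T^N)$.

\textup{(c)} For every $\mu>0$ and every $p>2$,
\[
\lim_{t\uparrow T^N}\,(T^N-t)^{-\mu}\int_t^{T^N}\|\nabla u\|^2=\infty,\qquad
\limsup_{t\uparrow T^N}\|u(t)\|_{L^p}=\infty .
\]
The domain and the solutions are axisymmetric, and the solutions have no swirl.
\end{theorem}

Part (a) cannot hold with $s=1$, by the result quoted in \S1. Hence we have

\begin{cor}
Let $0\le s\le1$. On the domain of Theorem \ref{main}, smallness of $u_0\in C^\infty_{0,\sigma}$ in $H^s$ implies global regularity if and only if $s=1$. Smallness in $L^p$, $1\le p\le\infty$, does not even give a lower bound for the lifespan.
\end{cor}

This is consistent with the small-data theorem of \cite{So,Mo}, which uses the fourth root of the Stokes operator and not the $H^{1/2}$ norm. From (c) and H\"older's inequality we obtain

\begin{cor}
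These solutions have $\int_0^{T^N}\|\nabla u\|^q\,dt=\infty$ for every $q>2$, and their kinetic energy is not H\"older continuous of any order on $[0,T^N)$.
\end{cor}

\section{Proof of Theorem \ref{main}}

There are seven steps. Steps 1 and 2 treat a model circuit, Steps 3 and 4 build the domain, and Steps 5--7 show that the flow follows the model.

\medskip
{\em Step} 1. \emph{The model circuit.}
For small $\theta>0$ put $D=d/dt+\theta$ and consider the filter
\begin{equation}\label{filter}
\begin{aligned}
\theta D(j_1-j_2)+\theta(j_1-j_3)&=e,\\
\theta D(2j_2-j_1)+\theta(j_2-j_3)&=0,\\
Dj_3+\theta(2j_3-j_1-j_2)&=-a.
\end{aligned}
\end{equation}
For zero initial data, $j_3=h*e-g*a$. The kernels $h,g$ and their derivatives decay exponentially, and $h(0)=0$, $g(0)=1$. Let $h_1$ be the function $j_3$ obtained for $e=a=0$ and initial data $(0,1/\theta,0)$.

In the unknowns $\theta j_1,\theta j_2,j_3$ the system has a regular limit as $\theta\to0$, which we consider first. In it $h'$ and $h_1'$ have Laplace transforms $(3s+1)/(s^2+3s+1)$ and $(s+1)/(s^2+3s+1)$. So
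\[
h(t)=1-(s_+e^{-s_+t}-s_-e^{-s_-t})/\sqrt5,\qquad s_\pm=(3\pm\sqrt5)/2 .
\]
This function is positive for $t>0$, equals $1$ at $t_*=\log(s_+/s_-)/\sqrt5<1$, and is increasing and strictly concave on $[0,2t_*]$. Put $c_0=\int_0^{t_*}h$. For a positive function $b$ define $s_b$ by $\int_0^{s_b}b=c_0$.

The map $\Gamma\mapsto\Gamma h(s_{\Gamma h})$ fixes $1$, with derivative $1-c_0h'(t_*)\in(0,1)$. It therefore sends a small compact interval $\mathcal J\subset[\frac12,\frac32]$ around $1$ into its interior. The function $h_1$ is increasing and concave, so $t/2\le h_1(t)^{-1}\int_0^th_1\le t$. Hence there is $\Gamma_0$ such that $b=\Gamma_0h_1$ has $b(s_b)=1$ and $s_b\le2c_0<2$.

We now fix $\theta>0$ so small that every member of $\mathcal B=\{\Gamma h:\Gamma\in\mathcal J\}\cup\{\Gamma_0h_1\}$ still satisfies
\begin{equation}\label{B}
b(s)\ge cs\ \text{ on }[0,3],\qquad c\le s_b<2,\qquad b(s_b)\in\operatorname{int}\mathcal J .
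\end{equation}
From here on $c,C$ denote absolute constants. Fix a sufficiently small $\eta>0$ and put
\[
\lambda=\eta^{20},\qquad R=\eta^2,\qquad L_4=\eta^{-13},\qquad M=\eta^{-5}.
\]
The circuit depends on one more parameter $\sigma\in(0,\lambda^4]$, the factor by which it will shorten a pulse. Constants that depend on $\sigma$ and $\eta$ are written $C_\sigma$. Put
\[
\kappa=\eta\sigma,\qquad\gamma=\eta/\sigma,\qquad\delta=e^{-c_0/\kappa},\qquad\nu=\delta/\kappa .
\]

Let $\beta\ge0$, $\beta\not\equiv0$, be smooth on $\R/\mathbf Z$; a bar denotes the mean over this circle. For $V\in\R$ the operator $V\partial_\xi-\nu\partial_\xi^2+\beta$ is coercive. So there are a unique periodic $W_V$ and a number $\varrho(V)>0$, both smooth in $V$, with
\[
VW_V'-\nu W_V''+\beta W_V=\varrho(V),\qquad \overline{W_V}=1 .
\]
Let the support of $\beta$ shrink to $0$ while $\bar\beta\to\infty$. Then $W_V/\varrho(V)$ is bounded in $H^1$ and converges to the solution of $VW'-\nu W''=1$, $W(0)=W(1)=0$. Computing the mean of that solution gives, locally uniformly in $V$,
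\[
\varrho(V)\to 4\nu s/(\coth s-1/s),\qquad s=V/2\nu .
\]
The limit exceeds $2|V|$. The excess is $\nu$ times a continuous function of $s$, equal to $12$ at $0$ and tending to $4$ at infinity. We can thus fix $\beta$ so that
\begin{equation}\label{law}
c\delta\le\kappa\varrho(y/2\kappa)-|y|\le C\delta\qquad\text{for }|y|\le4 .
\end{equation}

For small $\varepsilon>0$ let $k^2=\varepsilon\bar\beta/(\gamma-\theta)$ and $f=(1+k^2)\varepsilon^2/k^2$. Given $R_+>0$ and inputs $K,X\in L^2(0,T)$, the \emph{model} is the system for $j=(j_1,\dots,j_4)$, $y(t)$ and $w(\xi,t)$ formed by \eqref{filter} and
\begin{equation}\label{model}
\begin{gathered}
e=R(K-j_1),\qquad L_4Dj_4+R_+(j_4-X)=a,\\
\varepsilon D(w-\bar w)+\frac{y}{2\kappa}w_\xi-\nu w_{\xi\xi}+\beta w=d:=\overline{\beta w},\qquad y'+\gamma y=d,\\
\bar w+\varepsilon y=i:=j_3-j_4,\qquad a=\varepsilon Di+(1-f)d .
\end{gathered}
\end{equation}
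All initial values are zero, except possibly $j_2(0)$. In Steps 1 and 2, $\|\cdot\|_2$ is the $L^2$ norm in time. Put
\[
B^2=B(T)^2=j_2(0)^2+R\|K\|_2^2+R_+\|X\|_2^2 ,
\]
and assume that $B^2\le CM$.

Multiplying the equation for $w$ by $w$ shows that
\[
ai=\varepsilon iDi+(1-f)\Big(\varepsilon\overline{(w-\bar w)D(w-\bar w)}+\nu\overline{w_\xi^2}+\overline{\beta w^2}+\varepsilon y(y'+\gamma y)\Big).
\]
If we multiply the four equations for $j$ by $j_1,\dots,j_4$ and add, we therefore get
\begin{equation}\label{menergy}
\sup_t\,(|j|^2+L_4j_4^2)+\int_0^T\big(|j|^2+\nu\overline{w_\xi^2}+\overline{\beta w^2}\big)\le CB^2 .
\end{equation}
In particular the solution exists on $[0,T]$. Also $d\in L^2$ and $y,j\in H^1$, with norms at most $B$ times a constant independent of $\varepsilon$ and $T$.

Let $W=W_{y/2\kappa}$ and $\varrho=\varrho(y/2\kappa)$. The function $z=w-\bar wW$ has mean zero, vanishes initially, and satisfies
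\[
\varepsilon Dz+\frac y{2\kappa}z_\xi-\nu z_{\xi\xi}+\beta z=\text{const}(t)-\varepsilon D\big(\bar w(W-1)\big).
\]
Multiplying by $z$ gives $z=O(\varepsilon B)$ in $L^2_{t,\xi}$. Since $d=\varrho\bar w+\overline{\beta z}$ and $f=O(\varepsilon)$, we can fix $\varepsilon=\varepsilon(\sigma)$ so that $f<\frac12$ and
\begin{equation}\label{quasi}
\|d-\varrho i\|_2+\|a-\varrho i\|_2\le\delta^2B .
\end{equation}
Finally, put
\[
\mathcal N_0=|j|+|y|+\|w\|_{C^3},\qquad \mathcal N=\mathcal N_0+|j'|+|y'|+\|w_t\|_{C^3}.
\]
Energy estimates for the successive $\xi$-derivatives of $w$ give
\begin{equation}\label{N}
\|\mathcal N\|_2\le C_\sigma B,\qquad \sup_t\mathcal N_0\le C_\sigma .
\end{equation}
These choices can be made uniformly for $R_+\in[R/\lambda\sigma,\,2R/\lambda\sigma]$, the only range we need.

\medskip
{\em Step} 2. \emph{The valve shuts abruptly.}
Write $j_3=I-g*a$, so that $I=h*e+\theta j_2(0)h_1$.

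\begin{lemma}\label{fire}
Suppose that $B^2\le CM$ and $|I|\le\eta^2/4$ on $[0,t_0]$.

\textup{(i)} For $T\le t_0$ we have $\|a\|_{L^2(0,T)}\le C\nu B(T)$.

\textup{(ii)} Suppose also that $|I(t_0+s)-b(s)|\le\eta^{1/2}$ for $0\le s\le3$, with $b\in\mathcal B$. Then there are $t_1\in[t_0+c,t_0+2]$, $\Gamma\in\mathcal J$, and a function $q$ with $q(0)=0$, such that $\|a-q'-\gamma q\|_2\le\delta$ and
\[
\sup_{t\le t_1}|q|\le\eta^3,\qquad
\int_{t_1}^{t_1+5\sigma}|q-\Gamma|\le C\sigma\eta\log\frac1\eta,\qquad
\int_0^{t_1+5\sigma}a^2\le\frac C{\eta^2\sigma}.
\]
\end{lemma}

\begin{proof}
Let $q'+\gamma q=\varrho i$, $q(0)=0$. By \eqref{quasi}, both $\sup|q-y|$ and $\|a-q'-\gamma q\|_2$ are at most $\delta^2B$. By \eqref{menergy}, $|j_4|\le C\eta^4$. Put $m=(g'+\gamma g)*q$. As long as $|q|\le3$, \eqref{law} gives
\begin{equation}\label{q}
\kappa q'=-\eta^2q+(|q|+\omega)i,\qquad c\delta\le\omega(t)\le C\delta,\qquad i=I-q-m+O(\eta^4).
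\end{equation}
Let $t_1$ be the first time at which $|q|+|m|=\eta^3$. For $t\le\min(t_0,t_1)$ we have $|i|\le\eta^2/2$, hence $|q|\le C\delta$ and $|m|\le C\gamma\delta$. So $t_1>t_0$, and $\varrho\le C\nu$ on $[0,t_0]$. This proves (i).

For (ii) put $Z=\kappa\,\mathrm{sgn}(q)\log(1+|q|/\delta)$ and $t=t_0+s\le t_1$. Then $Z(t_0)=O(\kappa)$ and
\[
Z'=\vartheta i+O(\eta^2),\qquad \vartheta=\frac{|q|+\omega}{|q|+\delta}\in[c,C],\qquad i=b(s)+O(\eta^{1/2}).
\]
Moreover $\vartheta=1+O(\eta)$ unless $|Z|\le\kappa\log(1+1/\eta)$. For $s\le\eta^{1/4}$ we have $Z=O(\eta^{1/2})$. For larger $s$ we have $Z'\ge c\eta^{1/4}$ by \eqref{B}, so $Z$ spends a time $O(\eta)$ in the exceptional range. Hence
\[
Z=\int_0^sb+O(\eta^{1/2}).
\]
While $Z\le c_0/2$ we have $|q|+|m|\le C\gamma\delta^{1/2}$. From then until $t_1$ we have $q>0$ and $\kappa q'\ge cq$, so that $|m|\le C\eta^2q+C\gamma\delta^{1/2}$. It follows that $\eta^3/2\le q(t_1)\le\eta^3$, that $Z(t_1)=c_0+O(\eta)$, and that $t_1-t_0=s_b+O(\eta^{1/2})$. By \eqref{B} and the compactness of $\mathcal B$, the number $\Gamma=I(t_1)$ lies in $\mathcal J$.

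Since $\|e\|_2\le CM^{1/2}$, we have $|I'|\le CM^{1/2}$. So on $[t_1,t_1+5\sigma]$ we have $I=\Gamma+O(\eta)$, and $m=O(\eta^3+\gamma\sigma)=O(\eta)$ as long as $|q|\le3$. There \eqref{q} becomes
\[
\kappa q'=q\,(\Gamma-q+O(\eta)).
\]
By comparison with the logistic equation, $q$ stays in $[\eta^3/2,2]$, and $q=\Gamma+O(\eta)$ after a time $C\kappa\log(1/\eta)$. This gives the bound for $q-\Gamma$. The three time intervals just considered contribute at most $1$, $C/\kappa$ and $C\sigma/\kappa^2$ to $\int(\varrho i)^2$, which gives the bound for $a$.
\end{proof}

\medskip
{\em Step} 3. \emph{The domain before perforation.}
Only finitely many functions $C_\sigma$ of $\sigma$ occur in the proof. Choose $n_0$ large, let $\sigma_n=\lambda^4$ for $n\le n_0$, and let $\sigma_{n+1}\in\{\sigma_n,\sigma_n/2\}$. We make $\sigma_n$ tend to zero so slowly that $1/\sigma_n$ and all the $C_{\sigma_n}$ are at most $\log n$ for $n\ge n_0-1$. Put
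\[
\tau_n=\sigma_0\cdots\sigma_{n-1},\qquad E_n=n^5\lambda^n .
\]
Then $e^{-n^2}\le\tau_n\le\lambda^{4n}$, and
\begin{equation}\label{rate}
\lambda^n\tau_{n-1}^{-\mu}\to\infty\quad\text{exponentially, for every }\mu>0 .
\end{equation}
We write $P_n$ for a quantity bounded by a fixed power of $n$. A quantity is \emph{negligible}, written $\negl$, if it is $O(e^{-cn})$ uniformly in the other variables.

Stage $n\ge n_0$ realizes the model with $\sigma=\sigma_n$. Its units of time, length, flux, pressure and energy are $\tau_n$, $\tau_n^{1/2}$, $\lambda^n$, $n^5/\tau_n$ and $E_n$. To work \emph{in the units of stage $n$} means to apply the Navier--Stokes scaling by $\tau_n^{1/2}$, and to multiply Lebesgue measure by the constant that makes the energy $E_n$ equal to $1$. Fluxes and pressure differences in these units are called currents and voltages.

We describe the section of the domain in the half-plane $\{(r,z):r>0\}$. A thin channel of width $\varpi$ about a curve has \emph{inductance} $\int ds/(2\pi r\varpi)$, measured in the unit $n^5\lambda^{-n}$. The section is a thickened planar graph. Stage $n$ has the following edges, and four bounded faces numbered $1$ to $4$. The outer face is numbered $0$.
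\[
\begin{array}{llll}
\text{edge}&\text{type}&\text{value}&\text{adjacent faces}\\ \hline
\mathsf A_n\mathsf G_n&\text{resistor (the shunt)}&R&1,\ \text{and 4 of stage }n-1\\
\mathsf A_n\mathsf P,\ \mathsf G_n\mathsf G_{n+1}&\text{slits}&&1,0\\
\mathsf{PQ}&\text{coil}&\theta&1,2\\
\mathsf{QG}_{n+1}&\text{resistor}&\theta&1,3\\
\mathsf{PS}&\text{coil}&\theta&2,0\\
\mathsf{QS}&\text{resistor}&\theta&2,3\\
\mathsf{ST}&\text{coil}&1&3,0\\
\mathsf{TG}_{n+1}&\text{valve}&&3,4\\
\mathsf{TA}_{n+1}&\text{coil}&L_4&4,0
\end{array}
\]
The nodes become polygonal chambers, the edges become thin channels, and the faces become solid. Stage $n$ is drawn at size $n^{-2}$ near $(r,z)=(0,1/n)$, with the path $\mathsf A_n\mathsf{PSTA}_{n+1}$ facing the axis. The channels are as follows.

A \emph{resistor} is a rectangle of length comparable to $n^{-2}$ and width $\lambda^{n/4}$. Its inductance is negligible.

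A \emph{coil} has width $n^{-4}\lambda^{n/2}$. It follows a double spiral of curvature $O(n^2)$ in a disc of radius comparable to $n^{-2}$, and its turns are separated by at least its width. By varying its length we can give it any inductance between a negligible one and $cn$. We give it the value in the table.

A \emph{slit} is a rectangle of width $10\tau_n^{1/2}$ and length $\lambda^{-n/2}\tau_n^{1/2}$. Its inductance is negligible.

The \emph{valve} is the rectangle $0<x<n^2$, $0<z<\varepsilon n^5/A$, in local coordinates and the units of the stage. Here
\[
\ell=(\varepsilon/\nu)^{1/2},\qquad A=\ell k/(2\kappa\varepsilon^2).
\]
It is placed at the unscaled distance $\rho_n=\lambda^n/(2\pi An^2)$ from the axis, so that a current $i$ has mean velocity $Ai$ in it. Its diameter divided by $\rho_n$ is negligible.

We arrange that, after translation and dilation by $n^2$, the chambers converge to fixed polygons, and the mouths of the channels to distinct points on their sides. Everything lies in $r\ge cn^{-2}$, except for three sectors of fixed angle that point to a common point $O_n$ of the axis. The middle sector belongs to $\mathsf G_{n+1}$ and the outer two to $\mathsf T$. They end in a fixed figure of size $\rho_n$, lying in $r\ge c\rho_n$. In this figure the outer two join around the end of the middle one, and the valve is a gap in the wall that separates them from it. We round all corners by enlarging the solid very slightly, and rotate about the axis.

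The two slits of stage $n$ cut the domain into an \emph{upstream} part and a \emph{downstream} part; the latter contains the later stages. Let $\Omega_n$ be the part between the slits of stage $n$ (excluded) and those of stage $n+1$ (included). It contains the shunt of stage $n+1$. The first piece is $\Omega_{n_0-1}$. We write $\|\cdot\|_m$ and $\|\cdot\|_{m*}$ for the $L^2$ norms on $\Omega_m$ and on $\Omega_{m-1}\cup\Omega_m\cup\Omega_{m+1}$.

Next we define a drag coefficient $\alpha$. In the units of stage $n$ it equals $\theta$ on $\Omega_n$, with three exceptions. In the slits, $\alpha=0$. In a resistor, $\alpha$ is the constant whose product with the inductance is the value in the table. In particular the next shunt has the value
\[
R_+=R(1+1/n)^5/(\lambda\sigma_n)
\]
in the present units. For the valve, let $S$ be a continuous $n$-periodic function with $S(0)=0$, $S'=1$ on $(0,(1-f)n)$, and $S'=1-1/f$ on the rest of the period. Call the strips where $S'(z+kx)=1$ \emph{porous}, and the others \emph{free}. In the porous strips we add $\alpha_1(x)=\varepsilon^{-1}\beta(x/\ell)$ to $\theta$.

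\medskip
{\em Step} 4. \emph{Approximate solutions, and the holes.}
Let $\V_s\subset\V$ consist of the fields invariant under rotations about the axis and reflections in planes containing it. Symmetric test fields are dense in $\V_s$, by averaging. Each has the form $v=(2\pi r)^{-1}(-\psi_z,\psi_r)$, where the stream function $\psi$ is constant near each solid and zero on the outer one. Let $J_l^n(v)$ be its value on face $l$ of stage $n$, in the unit $\lambda^n$. The current through an edge is the difference of the values on the adjacent faces. We now use the units of stage $n$ and omit the index $n$.

For $l=1,\dots,4$ take a stream function equal to $1$ within distance $2$ of face $l$, and to $0$ within distance $2$ of the other solids. Let it be affine across the rest of each channel adjacent to face $l$, and zero in the other channels. Extend it into the adjacent chambers, using a function of the polar angle near the mouths and in the sectors, and keep its support near face $l$. Then mollify at unit scale, and call the resulting field $Y_l^0$. For $l=2$ we use the coil width divided by $n$, in place of the unit length, for the collars and the mollifier.

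In a chamber the gradient of the stream function is at most a constant over the sum of the width of the nearest mouth and the distance to it. In unscaled variables, the chambers therefore contribute at most $C\rho_n^{-1}\log(1/\tau_n)$ to the inductance. In our units this is $C_\sigma/n$. Away from the sectors their contribution is negligible.

In a coil or resistor, outside the collars, $Y_l^0$ equals the gradient of a function of arc length up to a negligible relative error. The increment of that function along the channel is the inductance. The collars occupy a fraction $O(1/n)$ of a coil and a negligible fraction of a resistor. Thus a current $\iota(t)$ produces, up to these errors, the voltage $(\text{value})\,D\iota$ in a coil and $(\text{value})\,\iota$ in a resistor.

\begin{lemma}\label{approx}
For a solution of the model there is a symmetric test field $U^0(t)$, linear in $(j,y,w)$ and equal to $\sum j_lY_l^0$ outside the valve, such that $|U^0|\le C_\sigma\mathcal N_0$ and
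\begin{multline*}
(U^0_t+U^0\cdot\nabla U^0-\Delta U^0+\alpha U^0,v)\\
=RKJ_1(v)+R_+XJ_4(v)+O(C_\sigma n^{-1/2}\mathcal N)\big(\|\nabla v\|+\|\alpha^{1/2}v\|\big)
\end{multline*}
for all $v\in\V_s$ with $J_4^{n-1}(v)=J_1^{n+1}(v)=0$.
\end{lemma}

\begin{proof}
We show that, up to the stated error, the left side is the sum over the edges of the voltage of $U^0$ times the current of $v$, and that the valve has voltage $a$. By \eqref{filter} and \eqref{model} this sum is $RKJ_1(v)+R_+XJ_4(v)$.

Outside the valve the claim follows from the remarks above. Indeed the first and second derivatives of $Y_l^0$ are $O(C_\sigma n^{-1/2})$ in $L^2$, and Poincar\'e's inequality holds in the slits with an absolute constant.

In the valve we may compute as in the plane, with negligible error. Put $\tilde v=\ell y/(2\kappa\varepsilon)$ and $\tilde w=Aw(x/\ell,t)$. Then $A\bar w+k\tilde v=Ai$. Take the stream function
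\[
Aix-\tilde v\,S(z+kx)+\int_0^x(\tilde w-A\bar w)\,dx ,
\]
where the last term is present only in the porous strips. The velocity is $(\tilde v,\tilde w)$ in the porous strips and $(\tilde v,A\bar w)-f^{-1}\tilde v\,(1,-k)$ in the free strips. By the equation for $w$, the operator in the lemma takes these two velocities to
\[
\big(D\tilde v+\alpha_1\tilde v,\ AD\bar w+Ad/\varepsilon\big)
\quad\text{and}\quad
(D\tilde v,AD\bar w)-f^{-1}D\tilde v\,(1,-k).
\]
Replacing $\alpha_1$ by its mean changes the first vector by the gradient of a bounded periodic function. The two constant vectors that remain have the same component along the interface direction $(1,-k)$ exactly when
\[
(1+k^2)f^{-1}D\tilde v+\varepsilon^{-1}\bar\beta\,\tilde v=kAd/\varepsilon .
\]
With our choice of $k$, $f$ and $A$, this is the equation $y'+\gamma y=d$. So the two vectors are the values of the gradient of a Lipschitz function. Its mean slope in the $z$ direction is $ADi+(1-f)Ad/\varepsilon=Aa/\varepsilon$. Over the length of the valve this gives the voltage $a$.

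Now cut off the bounded periodic terms within unit distance of the interfaces, and smooth $S$ at unit scale. Cut off the last two terms of the stream function within distance $O(n)$ of the boundary of the valve, and replace its first term by that of $j_3Y_3^0+j_4Y_4^0$. Alter the potential within distance $n^2$ of the ends so that it is constant on each end. These changes produce a residual $O(C_\sigma\mathcal N)$ on a fraction $O(C_\sigma/n)$ of the valve, and $O(C_\sigma\mathcal N/n)$ elsewhere. The valve has measure about $\varepsilon/A^2$ in our units, so the lemma follows.
\end{proof}

We now replace the drag by obstacles, as in \cite{CM,Al}. Lay a grid of side $2l$ on the section of $\Omega_n$. Take each square $Q$ that lies in the section and misses the slits, and let $x_Q$ be its centre. Remove from it the closed disc with centre $x_Q$ and radius $le^{-\Lambda}$, where $\Lambda=\pi/(l^2\alpha(x_Q))$. Doing this for every $n$, with $l=l_n$ to be chosen, defines $\Omega$. It is bounded and connected, and its boundary is smooth except at the origin. From now on $\V_s$ and $\Omega_n$ refer to $\Omega$.

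Let $s=|x-x_Q|$. Take a smooth $\zeta_Q(s)$ equal to $1$ for $s\le2le^{-\Lambda}$, to $\Lambda^{-1}\log(l/s)$ for $3le^{-\Lambda}\le s\le l/2$, and to $0$ for $s\ge3l/4$, with $s|\zeta_Q'|+s^2|\zeta_Q''|\le C/\Lambda$. If a smooth field $U$ has stream function $\psi$, let $\mathcal C_nU$ have stream function $-\sum_Q\zeta_Q(\psi-\psi(x_Q))$. Then $U+\mathcal C_nU$ vanishes near the holes of $\Omega_n$.

\begin{lemma}\label{holes}
For fixed $n$ and $l\to0$, uniformly in $U$ and $v\in\V_s$,
\begin{gather*}
\|\alpha^{1/2}v\|_n\le C\|\nabla v\|_n,\qquad
\sup|\mathcal C_nU|\le C\sup|U|,\qquad \|\mathcal C_nU\|=o(1)\sup|U|,\\
\|\nabla\mathcal C_nU\|\le C\|\alpha^{1/2}U\|_n+o(1)\|U\|_{C^1},\\
(\nabla\mathcal C_nU,\nabla v)=\int_{\Omega_n}\alpha U\cdot v+o(1)\|U\|_{C^1}\|\nabla v\|_n .
\end{gather*}
\end{lemma}

\begin{proof}
Integrals over $Q$ are planar. Since $v$ vanishes on the hole, its mean over the circle $s=l$ has square at most $(\Lambda/2\pi)\int_Q|\nabla v|^2$. Hence $\alpha(x_Q)\int_Q|v|^2\le C\int_Q|\nabla v|^2$. The step function with values $\alpha(x_Q)$, extended by zero, tends to $\alpha$ in $L^2$. The difference is handled by Sobolev's inequality on the unperforated piece. This proves the first bound. The next two follow from the form of $\zeta_Q$.

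On $Q$, the Laplacian of the stream function of $\mathcal C_nU$ is
\[
2\Lambda^{-1}\,\nabla\psi(x_Q)\cdot\nabla\log s\qquad(le^{-\Lambda}<s<l),
\]
up to an error $O(\Lambda^{-1})\|U\|_{C^1}$ in $L^2(Q)$. There are $O(l^{-2})$ squares and $\Lambda^{-1}=O(l^2)$, so the total error is $O(l)\|U\|_{C^1}$. Integrating the square of the main term gives the fourth bound.

Let $\varphi$ be the stream function of $v$. Since $\nabla\varphi=0$ near $x_Q$, Green's formula shows that $\int_{s<l}\nabla\log s\ \Delta\varphi$ is $2\pi$ times the mean of $\nabla\varphi$ over $s=l$. That mean differs from the mean over $Q$ by at most $C\|\nabla^2\varphi\|_{L^2(Q)}$. Also $4\pi/\Lambda=\alpha(x_Q)|Q|$. Now, with the same constant factor,
\[
(U,v)=\int r^{-1}\nabla\psi\cdot\nabla\varphi,\qquad
(\nabla U,\nabla v)=\int r^{-1}(\Delta\psi-\psi_r/r)(\Delta\varphi-\varphi_r/r).
\]
Apply the second formula to $\mathcal C_nU$. The lower order terms tend to zero, after an integration by parts, because $\|\mathcal C_nU\|\to0$. In the main term freeze $r$ on each square and sum over $Q$. This gives the last assertion.
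\end{proof}

Let $U$ and $Y_l$ be $U^0$ and $Y_l^0$ with the correctors of $\Omega_{n-1}$ and $\Omega_n$ added. We choose each $l_n$ so small that the errors of Lemma \ref{holes} are negligible for the fields of stages $n$ and $n+1$. We also require $\|\mathcal C_nY_2^0\|\le\tau_n^{\,n}$. Then $|U|\le C_\sigma\mathcal N_0$, and for $v$ as in Lemma \ref{approx},
\begin{equation}\label{res}
(U_t+U\cdot\nabla U,v)+(\nabla U,\nabla v)
=RKJ_1(v)+R_+XJ_4(v)+O(C_\sigma n^{-1/2}\mathcal N)\|\nabla v\| .
\end{equation}
Here the nonlinear terms of $U$ and $U^0$ are compared in the form $(U\otimes U,\nabla v)$. Schwarz's inequality in the coils, with Lemma \ref{holes}, gives
\begin{equation}\label{poin}
|J^n(v)|\le C\|v\|_n\le C\|\nabla v\|_n .
\end{equation}

For $N>n_0+1$ our initial datum is $u_0^N=(\Gamma_0/\theta)Y_2$, taken in stage $N$ and returned to unscaled variables. It is a test field supported in $\Omega_N$, and
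\begin{equation}\label{data}
\|u_0^N\|^2+\tau_N\|\nabla u_0^N\|^2\le CE_N .
\end{equation}
All lengths used to define $Y_2^0$ are at least $N^{-5}\lambda^{N/2}$, and the flux is $C\lambda^N$. Hence $\sup|u_0^N|\le P_N\lambda^{N/2}$. The uncorrected part of $u_0^N$ has $L^2$ norm at most $P_N\lambda^{N/2}$ and $H^1$ norm at most $P_N$. The corrector has $L^2$ norm at most $\tau_N^{\,N}$ and $H^1$ norm at most $\tau_N^{-1/2}$. Interpolating for each part separately proves (a).

\medskip
{\em Step} 5. \emph{Separating the stages.}
Fix $N$. Galerkin's method in $\V_s$ gives a global symmetric Leray--Hopf solution $u$ with datum $u_0^N$. Extend it to $t<0$ as $\chi_0(t/\tau_N)u_0^N$, where $\chi_0$ is smooth, $\chi_0(0)=1$, and $\chi_0=0$ on $(-\infty,-1]$. For $t<0$ it solves the equation with a smooth force supported in $\Omega_N$.

Choose a stretch of unit length in each slit of stage $n$, and call the pair $\Sigma$. Let $\chi$ pass from $0$ upstream to $1$ downstream within $\Sigma$. If $\psi$ and $\Psi_1$ are the stream functions of $v\in\V_s$ and $Y_1$, let $\Pi_nv$ have stream function
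\[
\chi\,(\psi-J_1(v)\Psi_1)+J_1(v)\Psi_1 .
\]
The bracket vanishes on both walls of each slit, so $\Pi_nv\in\V_s$. Downstream of $\Sigma$ we have $\Pi_nv=v$, and upstream we have $\Pi_nv=J_1(v)Y_1$. On $\Sigma$ the $L^2$ and $H^1$ norms of $\Pi_nv$ are bounded by $C$ times those of $v$ and $J_1(v)Y_1$.

By Step 4, $Y_1$ is supported in $r\ge cn^{-2}$. It is negligible in $L^2(\Omega_{n-1})$, and in $H^1$ of the slits. By Lemma \ref{holes},
\begin{equation}\label{port}
\int_{\text{upstream of }\Sigma}\nabla Y_1:\nabla v
=R\big(J_1^n(v)-\lambda^{-1}J_4^{n-1}(v)\big)+\negl\,\|\nabla v\|_{n-1}.
\end{equation}
There are about $\lambda^{-n/2}$ disjoint choices of $\Sigma$. So $\Sigma$ can be chosen to carry a negligible fraction of any few given squared norms.

Define, in the units of stage $n$,
\[
K_n=\lambda^{-1}J_4^{n-1}(u),\qquad X_n=\lambda J_1^{n+1}(u),\qquad
F_n(T)^2=\int_0^T\Big(RK_n^2+\sum_{m\ge n}\|\nabla u\|_m^2\Big)dt .
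\]
The end points of time intervals will be named in unscaled time. By \eqref{poin} for stage $n+1$,
\begin{equation}\label{X}
R_+X_n^2\le CR\,\|\nabla u\|_{n+1}^2 .
\end{equation}
By Lemma \ref{holes}, $R(K_n-J_1(u))^2\le C\|\nabla u\|_{n-1}^2$. With \eqref{EI}, \eqref{poin} and \eqref{data} this gives
\begin{equation}\label{start}
F_n(\infty)^2+R\|K_n-J_1^n(u)\|_2^2\le C\qquad(n\le N).
\end{equation}
We say that $H(n,T)$ holds if $F_m(T)^2\le M$ for all $m\le n$.

The operators $\Pi_n$ are not symmetric in $L^2$. To use them in an energy estimate we need half a time derivative of $u$. The rest of this step is in unscaled variables. For symmetric fields,
\begin{equation}\label{lad}
\begin{aligned}
\|r^{1/4}v\|_{L^4(\Omega_m)}^2&\le C\|v\|_{m*}\|\nabla v\|_{m*},\\
\|r^{1/4}v\|_{L^4(\R\times\Omega_m)}^2&\le C\Big(\int\big\||\partial_t|^{1/2}v\big\|_{m*}^2\,dt\int\|\nabla v\|_{m*}^2\,dt\Big)^{1/2}.
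\end{aligned}
\end{equation}
To see this, cut $r^{1/2}v$ off inside the neighbouring slits, and apply the embeddings $\dot H^{1/2}(\R^2)\subset L^4$ and $\dot H^{1/4}(\R)\subset L^4$. The lower order terms are absorbed by \eqref{poin}, since $\tau_m^{1/2}\le\rho_m$.

\begin{lemma}\label{half}
Let $n\ge N$ and suppose that $H(n,T)$ holds. Let $\tilde u$ equal $u$ for $t\le T$ and be even about $T$. Then the numbers
$H_m^2=\int\||\partial_t|^{1/2}\tilde u\|_m^2\,dt$ are all finite, and $H_m^2\le P_nE_n$ for $|m-n|\le2$.
\end{lemma}

\begin{proof}
Put $G_m^2=\int\|\nabla\tilde u\|_{m*}^2\,dt$. By hypothesis and \eqref{data}, $G_m^2\le P_n\lambda^{\min(m,n)}$. We have $(\tilde u_t,v)=(\mathcal S,\nabla v)$ for $v\in\V_s$, where $\mathcal S=\pm(\nabla\tilde u-\tilde u\otimes\tilde u)$ for $0<t<2T$. For other $t$, \eqref{poin} lets us take $\mathcal S$ supported in $\Omega_N$, with $L^2_{t,x}$ norm at most $CG_N$. Since $\mathcal S\in L^1_tL^2$, the Fourier transforms in time satisfy
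\[
\sqrt{-1}\,\omega\,(\hat u,v)=(\hat{\mathcal S},\nabla v)\qquad(\omega\in\R).
\]
Let $c_m=\lambda^{2|m-n|}$ and take $v=c_{n_0-1}\hat u+\sum_{m\ge n_0}(c_m-c_{m-1})\Pi_m\hat u$. For each $m$ choose the stretch $\Sigma$ on which $\hat u(\omega)$ has the least $L^2$ norm. Then $\Pi_m\hat u$ differs from the restriction of $\hat u$ to the downstream side by a field supported in $\Omega_{m-1}$, of norm $O(e^{-cm})\|\hat u\|_{m*}$. Hence
\[
|\omega|\sum c_m\|\hat u\|_m^2\le\sum c_mP_m\|\hat{\mathcal S}\|_m\|\nabla\hat u\|_{m*}.
\]
Integration in $\omega$ gives
\[
\sum c_mH_m^2\le\sum c_mP_mG_m\big(G_m+\|\tilde u\|_{L^4(\R\times\Omega_m)}^2\big).
\]
On $\Omega_m$ we have $1/r\le P_m\lambda^{-m}$. So the first inequality of \eqref{lad} and \eqref{EI} show that the right side is finite. We may therefore use the second inequality of \eqref{lad} and absorb the $H_m$. This gives
\[
\sum c_mH_m^2\le\sum c_mP_m(G_m^2+\lambda^{-m}G_m^4)\le P_n\lambda^n .\qedhere
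\]
\end{proof}

\medskip
{\em Step} 6. \emph{The flow follows the model.}
For $n\ge N$ let $(j,y,w)$ solve the model with $\sigma=\sigma_n$ and the true inputs $K=K_n$, $X=X_n$. Take $j_2(0)=\Gamma_0/\theta$ if $n=N$, and $j_2(0)=0$ otherwise. By \eqref{X} and \eqref{start}, $B\le C$ for $n=N$, and $B(T)\le CF_n(T)$ for $n>N$.

\begin{lemma}\label{compare}
Suppose that $H(n,T)$ holds, and put $\mathcal E=C_\sigma n^{-1/2}B(T)+\negl$. In the units of stage $n$,

\textup{(i)} $\|J^n(u)-j\|_{L^2(0,T-\tau_n)}\le\mathcal E$;

\textup{(ii)} $F_{n+1}(T')\le C\eta^{-1}\sigma_n^{1/2}\|a\|_{L^2(0,T'+\tau_{n+1})}+\mathcal E$ whenever $T'+\tau_{n+1}\le T-\tau_n$.
\end{lemma}

\begin{proof}
By Lemma \ref{half} we can choose the stretches $\Sigma$ of stages $n$ and $n+1$, independent of time, so that $\tilde u$ is negligible on them in $L^2_tH^1$ and in $H^{1/2}_tL^2$. Write
\[
u=U+v+u^e,\qquad v=\Pi_nu-\Pi_{n+1}u-U .
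\]
We extend $U$ to $t<0$ in the same way as $u$, so that $v=0$ there. The field $v$ is admissible in \eqref{res}, and $J^n(v)=J^n(u)-j$.

Apart from the stretches $\Sigma$, the supports of $v$ and $u^e$ meet in only two places. Upstream of the slits of stage $n$ we have $v=J_1(v)Y_1$. Upstream of those of stage $n+1$, the field $\Pi_{n+1}u$ is $J_1^{n+1}(u)$ times the field $Y_1$ of the next stage. Let $\phi(t)$ be nonincreasing, with Lipschitz constant at most $C_\sigma$, equal to $1$ for $t\le0$ and to $0$ after $T$. We estimate the three kinds of terms that live on the overlap.

First, in each part of the overlap one of $v$, $u^e$ is negligible in $H^{1/2}_tL^2$, and the other is at most $P_n$ in that norm. This follows from \eqref{poin}, \eqref{N} and Lemma \ref{half}. Hence the pairing $\int(u^e_t,\phi v)\,dt$ is negligible.

Second, the overlap lies in $r\ge cn^{-2}$. By \eqref{lad} and H\"older's inequality, a trilinear term integrated over it is at most $P_nE_n^{3/2}$ in unscaled variables. In our units this is negligible.

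Third, \eqref{port} for stages $n$ and $n+1$ gives
\[
\int\phi\,(\nabla u^e,\nabla v)=-\int\phi\,\big(RKJ_1(v)+R_+XJ_4(v)\big)+\negl .
\]

The field $\phi v$ belongs to $H^{1/2}_tL^2\cap L^2_t\V_s$ and is supported in finitely many pieces, on which $u\in L^4_{t,x}$. By translation and mollification in time it is an admissible test field for \eqref{NS}. Subtract \eqref{res}. The terms with $K$ and $X$ cancel, and $(u\cdot\nabla v,v)=0$. We are left with
\[
\int\big(-\tfrac12\phi'\|v\|^2+\phi\|\nabla v\|^2\big)
\le C_\sigma\int\phi\,\big(\mathcal N_0\|v\|+n^{-1/2}\mathcal N\big)\|\nabla v\|+\negl .
\]
Take $\phi=\phi_0\exp(-C_\sigma^2\int_0^t\mathcal N_0^2)$, where $\phi_0$ falls linearly from $1$ to $0$ on $[T-\tau_n,T]$. By \eqref{N} and Young's inequality, $\|\nabla v\|_{L^2(0,T-\tau_n;L^2)}\le\mathcal E$. With \eqref{poin} this proves (i).

For (ii), let $\phi$ fall linearly from $1$ to $0$ on $[T',T'+\tau_{n+1}]$. Put $u^+=\Pi_{n+1}u$ and $u^-=u-u^+$. Test the equation, on the whole time axis, with $\phi u^-$. Subtract the result from the energy inequality integrated against $-\phi'$. The work of the force for $t<0$ cancels. The terms
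\[
\int(u^+_t,\phi u^-),\qquad\int\phi'(u^+,u^-),\qquad\int\phi\,(u\cdot\nabla u^+,u^-)
\]
are negligible as above. So $\int\phi\,(\nabla u,\nabla u^+)\le\negl$. Write $\|\cdot\|_\phi$ for the norm of $L^2(\phi\,dt)$. By \eqref{port},
\begin{equation}\label{tail}
\int\phi\sum_{m>n}\|\nabla u\|_m^2\le R_+\|X\|_\phi\|J_4(u)\|_\phi+\negl .
\end{equation}
Together with \eqref{X} this gives $\|X\|_\phi\le\frac12\|J_4(u)\|_\phi+\negl$. Multiply the equation for $j_4$ by $\phi j_4$ and use (i). The result is $\|J_4(u)\|_\phi\le2\|a\|_\phi/R_+ +\mathcal E$. Finally, $E_n/E_{n+1}\le1/\lambda$, so \eqref{tail} gives
\[
F_{n+1}(T')^2\le C\lambda^{-1}R_+\|J_4(u)\|_\phi^2+\negl .
\]
Since $\lambda R_+\ge\eta^2/\sigma_n$, (ii) follows.
\end{proof}

\medskip
{\em Step} 7. \emph{The cascade.}
Let $I_n$ be defined like $I$ in Step 2, but with the true voltage $e_n=R(K_n-J_1^n(u))$ in place of $e$. We construct times $t_n$, $n\ge N$, such that with $T_n=t_n+4\tau_n$ and some $b_n\in\mathcal B$,
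\begin{equation}\label{ind}
\begin{gathered}
H(n,T_n)\text{ holds},\qquad |I_n|\le\eta^2/5\ \text{ up to time }t_n,\\
|I_n-b_n(s)|\le\tfrac12\eta^{1/2}\ \text{ at time }t_n+s\tau_n\quad(0\le s\le3).
\end{gathered}
\end{equation}
For $n=N$ take $t_N=0$ and $b_N=\Gamma_0h_1$. By \eqref{start} we have $\|e_N\|_2\le C\eta$, so \eqref{ind} holds.

Assume \eqref{ind} for $n$. The errors $\mathcal E$ are as small as we please, even after multiplication by $C_\sigma$, because $n_0$ is large. So Lemma \ref{compare}(i) shows that $I$ satisfies the hypotheses of Lemma \ref{fire}. Let $t_{n+1}$ be the time, and $\Gamma$ the number, given by Lemma \ref{fire}(ii). Then
\[
c\tau_n\le t_{n+1}-t_n\le2\tau_n .
\]
By Lemma \ref{compare}(ii), $F_{n+1}(T_{n+1})\le C\eta^{-2}$. Since $T_{n+1}<T_n$ and $M=\eta^{-5}$, this proves $H(n+1,T_{n+1})$.

Let $s$ be time in the unit $\tau_{n+1}$. Up to time $T_{n+1}$, the bound for $F_{n+1}$ gives
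\[
L_4\|j_4\|_{L^2(ds)}\le CL_4\lambda\eta^{-3}=C\eta^4 .
\]
We have $e_{n+1}=(1+1/n)^{-5}\sigma_nR_+(J_4^n(u)-X_n)$. So the equation for $j_4$ gives
\[
(1+1/n)^5e_{n+1}=\partial_sq+\eta q-L_4(\partial_s+\theta\sigma_n)j_4+O(\eta^4)\quad\text{in }L^2(ds).
\]
Convolve with $h$ in $s$ and use $h(0)=0$. This yields
\[
I_{n+1}=(h'+\eta h)*q+O(\eta^4).
\]
By Lemma \ref{fire}(ii), this is $O(\eta^3)$ up to time $t_{n+1}$. At time $t_{n+1}+s\tau_{n+1}$, $0\le s\le3$, it is $\Gamma h(s)+O(\eta\log(1/\eta))$. So \eqref{ind} holds for $n+1$, with $b_{n+1}=\Gamma h$.

Put $T^N=\lim t_n$. Then $T^N-t_n\le3\tau_n$, and in particular $T^N\le3\tau_N\to0$.

\emph{Proof of} (c). On $[t_n,t_{n+1}]$ the model has $i=b_n+O(\eta^{1/2})$. By Lemma \ref{compare}(i), the true current through the valve has $L^2$ norm at least $c$ there. So \eqref{poin} gives, in unscaled variables,
\[
\int_{t_n}^{t_{n+1}}\|\nabla u\|^2\ge cE_n .
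\]
For $t\in[t_{n-1},t_n]$ we have $T^N-t\le3\tau_{n-1}$, and the first assertion follows from \eqref{rate}. Also, at some time in $[t_n,t_{n+1}]$ the mean speed in the valve is at least $cA\tau_n^{-1/2}$. The valve has volume at least $\rho_n\tau_n$. At that time $\|u\|_{L^p}\ge P_n^{-1}\lambda^{n/p}\tau_n^{1/p-1/2}$, which tends to infinity for $p>2$.

\emph{Proof of} (b). Fix $n$, and put $T_m'=t_n+2\tau_m$ for $m>n$. Then $T'_m\le t_m$. Lemma \ref{fire}(i) and Lemma \ref{compare}(ii), with $B\le CF_m$, give
\[
F_{m+1}(T'_{m+1})\le\tfrac12F_m(T'_m)+O(e^{-cm}).
\]
So $F_m(t_n)$ decays exponentially in $m$. Since $E_m/\rho_m\le P_m$, the function
\[
\Theta(t)=\sum_m\rho_m^{-1}\|\nabla u(t)\|_{m*}^2
\]
is integrable on $(0,t_n)$. By \eqref{lad}, $u\in L^4((0,t_n)\times\Omega)$, so energy identities are valid on this interval. For $z(t)=u(t+s)-u(t)$, \eqref{lad} gives
\[
\frac12\frac d{dt}\|z\|^2+\|\nabla z\|^2=-(z\cdot\nabla u,z)\le\frac12\|\nabla z\|^2+C\Theta\|z\|^2 .
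\]
Because $u_0^N$ is a test field, the energy identity for $u-u_0^N$ gives $\|z(0)\|=O(s)$. Gronwall's inequality now shows that $u_t\in L^2(0,t_n;\V)$, so $u\in C([0,t_n];\V)$. As $n$ is arbitrary, $u$ is strong on $[0,T^N)$. This completes the proof of Theorem \ref{main}.

\section{Application to smooth domains}

For the vector Burgers equation, the maximum principle gives
\[
\sup|u(t)|\le\sup|u_0|,\qquad
\|\nabla u(t)\|^2\le\|\nabla u_0\|^2\exp\big(\tfrac12t\sup|u_0|^2\big)
\]
on every smoothly bounded domain. Bounds that do not depend on the domain pass to arbitrary open sets by exhaustion, as in \cite{X}. For the Navier--Stokes equations there is no such bound above the energy exponents, even when every solution involved is regular.

\begin{theorem}
Let $\epsilon>0$ and $s<1$. There are $u_0\in C^\infty_{0,\sigma}(\R^3)$ with $\sup|u_0|+\|u_0\|_{H^s}<\epsilon$, and smoothly bounded domains $\Omega^k\supset\operatorname{supp}u_0$ contained in a fixed ball, with the following property. The solution $u^k$ of \eqref{NS} in $\Omega^k$ is strong for all time, but for all $p,q>2$,
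\[
\sup_{t<\epsilon}\|u^k(t)\|_{L^p}\to\infty,\qquad
\int_0^\epsilon\|\nabla u^k\|^q\,dt\to\infty\qquad(k\to\infty).
\]
\end{theorem}

\begin{proof}
Take $u_0=u_0^N$ with $N$ large. Exhaust $\Omega$ by smooth domains of revolution $\Omega^k$ with compact closure in $\Omega$. Each stays away from the axis. So the last argument of Step 7, with $\Theta$ a multiple of $\|\nabla u^k\|^2$, shows that $u^k$ is strong for all time.

Extend $u^k$ by zero. By \eqref{EI} and the usual compactness argument, every subsequence has a further subsequence that converges to a Leray--Hopf solution in $\Omega$. On $[0,T^N)$ this limit is the strong solution of Theorem \ref{main}. If either quantity stayed bounded along a subsequence, lower semicontinuity would contradict Theorem \ref{main}(c).
\end{proof}

\end{document}
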